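\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\Cc{\mathcal{C}}
\def\Dc{\mathcal{D}}
\def\bW{\mathbf{W}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Support and ergodicity for the sine-Gordon dynamics]
{Global continuity of the solution map for the dynamical sine-Gordon model, with applications to the Support Theorem and to ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The dynamical sine-Gordon model on the two-dimensional torus has local solutions in the whole subcritical range $\beta^2<8\pi$. We show that in this range the solution map is globally defined, and Lipschitz on bounded sets. We then construct delayed shifts of the noise which cancel the renormalised nonlinearity, following the rough path proof of the Stroock--Varadhan theorem. As a consequence, the law of the solution has full support in path space. For positive mass the same shifts yield a unique invariant measure, which has full support and attracts every initial datum exponentially fast. No smallness of the coupling constant is assumed.
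\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on the dynamical sine-Gordon model}

Let $\xi$ be space-time white noise on $\R\times\T^2$. The stochastic quantisation equation of the sine-Gordon field is
\begin{equation}\label{SG}
 \partial_t u=\tfrac12\Delta u-m^2u+\lambda\sin(\beta u)+\xi .
\end{equation}
Its solution is a distribution, so the sine has to be renormalised. The natural driving signal is not $\xi$ but the imaginary chaos $:\!e^{\pm i\beta\Phi}\!:$, where $\Phi$ is the Gaussian part of $u$. For $\beta^2\ge4\pi$ this signal must be enhanced by iterated integrals, whose number diverges as $\beta^2\uparrow8\pi$. Hairer and Shen \cite{HS} constructed local solutions for $\beta^2<16\pi/3$, and Chandra, Hairer and Shen \cite{CHS} did so for all $\beta^2<8\pi$.

The local theory leaves three questions open. Can the solution explode? What is the support of its law? Does it forget its initial datum?

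Explosion was excluded slightly beyond $4\pi$ by Chandra, Feltes and Weber \cite{CFW}, and for $\beta^2<6\pi$ by Bringmann and Cao \cite{BC}. Bauerschmidt and Bodineau \cite{BB} proved a logarithmic Sobolev inequality for the massive model, uniform in the lattice spacing, again for $\beta^2<6\pi$. These are the best results known to us on the first and third questions. Support theorems are available for the generalised parabolic Anderson model \cite{CF}, for $\Phi^4_2$ \cite{TW} and, by work of Hairer and Sch\"onbauer \cite{HSch}, for a large class of equations whose enhanced noise lies in a finite Wiener chaos. The imaginary chaos is not of this kind, and we know of no support theorem for (\ref{SG}) with $\beta^2\ge4\pi$. Absolute continuity with respect to the linear equation cannot be expected there, since the sine-Gordon measure becomes singular with respect to the free field \cite{GM}.

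We answer the three questions for every $\beta^2<8\pi$. Our guide is Friz's proof \cite{F} of the Stroock--Varadhan theorem, which builds on \cite{MS} and \cite{LQZ}. That proof combines a Lipschitz estimate for the It\^o-map, in a H\"older metric on the enhanced noise, with the shift
$$
 \omega\mapsto\omega-\omega^{ad}(n)+h .
$$
Here $\omega^{ad}(n)$ is the piecewise linear interpolation of $\omega$, delayed by one step. Each increment is thus removed, at constant speed, during the following step. We apply this device to the increments produced by the {\it nonlinearity}. They are far too large to be summed. But each one is small, and none survives for more than two steps.

\subsection{Definitions and outline}

Throughout, $\T^2=\R^2/\Z^2$, $\beta>0$, $\beta^2<8\pi$, $\lambda\in\R$ and $m\ge0$. Put
$$
 L=\partial_t-\tfrac12\Delta+m^2,\qquad P_t=e^{t(\Delta/2-m^2)},\qquad \ell=2\pi/\beta .
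$$
Fix $\kappa$ with $0<3\kappa<2-\beta^2/4\pi$. The state space $\Cc$ is the closure of $C^\infty(\T^2)$ in the H\"older--Besov space $B^{-\kappa}_{\infty,\infty}$. We write $|\cdot|_p$ for the norm of $L^p(\T^2)$, and normalise the norm of $\Cc$ so that $\|g\|\le|g|_\infty$. For $h:I\to\Cc$, the symbols $\|h\|_I$ and $\|h\|_{q,I}$ denote the supremum and the $L^q(I)$-norm of $\|h(t)\|$. A {\it control} is a locally bounded, piecewise continuous function of time with values in $\Cc$.

Let $\rho$ be a smooth function of integral one, supported in the unit ball of $\R^3$ and even in each space variable. For $0<\epsilon\le1$ set $\rho_\epsilon(t,x)=\epsilon^{-4}\rho(t/\epsilon^2,x/\epsilon)$ and $\xi_\epsilon=\rho_\epsilon*\xi$. Let $K$ be a truncated heat kernel as in \cite{HS,CHS}. It agrees with the Green function of $\partial_t-\frac12\Delta$ near the origin, is smooth elsewhere, and is supported in $\{0\le t\le1,\ |x|\le1\}$. Put
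$$
 \Phi=K*\xi,\qquad \Phi_\epsilon=K*\xi_\epsilon,\qquad
 C_\epsilon=\exp\big(\tfrac12\beta^2\,\E\,\Phi_\epsilon(0,0)^2\big).
$$
For $u_0\in\Cc$ and a control $h$, let $u_\epsilon=u_\epsilon^h(t;s,u_0)$ solve
\begin{equation}\label{reg}
 Lu_\epsilon=\lambda C_\epsilon\sin(\beta u_\epsilon)+\xi_\epsilon+h,\qquad u_\epsilon(s)=u_0 .
\end{equation}
This means that $u_\epsilon=X_\epsilon+W_\epsilon$, where $X_\epsilon$ is the mild solution for $\lambda=0$ and
\begin{equation}\label{mild}
 W_\epsilon(t)=\lambda C_\epsilon\int_s^tP_{t-\tau}\sin\big(\beta(X_\epsilon+W_\epsilon)(\tau)\big)\,d\tau .
\end{equation}
Since $X_\epsilon$ is a continuous function for $t>s$, and the sine is bounded and Lipschitz, (\ref{mild}) has a unique global solution. We call $X_\epsilon$ the {\it linear part} and $v_\epsilon=u_\epsilon-\Phi_\epsilon$ the {\it remainder}. We omit $h$ when $h=0$, and $\epsilon$ when $\epsilon=0$. Constants may depend on $\beta,\lambda,m,\kappa,K$.

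{\bf Section \ref{sec2}} states what we need from the local theory. In {\bf Section \ref{sec3}} we prove that the solution map is Lipschitz on bounded sets, over any time horizon. In particular $u_\epsilon$ converges to a global solution $u$. {\bf Section \ref{sec4}} contains the delayed shifts. In {\bf Section \ref{sec5}} we deduce that the support of $u$ consists of {\it all} paths in $C([0,T],\Cc)$ which start at $u_0$. In {\bf Section \ref{sec6}} we take $m>0$ and show that solutions driven by the same noise approach each other exponentially fast. This gives a unique, exponentially attracting invariant measure.

{\bf Remarks:}

-- Non-explosion comes from the comparison principle and the periodicity of the sine. Comparison was used for a non-explosion criterion for the generalised parabolic Anderson model in \cite{CFG}.

-- Deducing full support from the density of the smooth translates of a sample is a familiar step, see \cite{CF,HSch} and, for rough paths, \cite{BGN}. Postponing a drift in order to smooth it is the idea of the time-shifted Girsanov method \cite{MSu}. In contrast to \cite{CF,HSch}, we never determine the support of the enhanced noise.

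-- Coupling by reversing the order of two solutions is due to Butkovsky and Scheutzow \cite{BS}. Order was used to synchronise the $\Phi^4$ dynamics in \cite{GT}.

-- All stochastic estimates on the enhanced noise are taken from \cite{CHS}. We work in finite volume, and we do not address the identification of the invariant measure with other constructions of the sine-Gordon field.

\section{A primer on the local theory}\label{sec2}

We use the language of \cite{H}, with parabolic scaling. It is needed only here and in the appendix. Fix $\alpha>\beta^2/4\pi$ close to $\beta^2/4\pi$, so that $\alpha+3\kappa<2$. The regularity structure has two noise symbols $\Xi_\pm$ of homogeneity $-\alpha$ and an integration map $\mathcal I$ of order $2$. Its symbols are products of a Taylor monomial, at most one noise symbol, and factors $\mathcal I(\tau_i)$, up to a fixed large homogeneity. Set
$$
 F(V)=\frac{\lambda}{2i}\big(e^{i\beta V}\Xi_+-e^{-i\beta V}\Xi_-\big).
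$$
For a compact interval $I$, let $\tn{Z}_I$ and $\tn{Z;Z'}_I$ be the size and the distance of models over a neighbourhood of $I\times\T^2$ of fixed width. The following is the construction of \cite{CHS}.

\begin{theorem}[Chandra--Hairer--Shen]\label{thmCHS}
There are random models $Z^\epsilon$, $0\le\epsilon\le1$, which are functions of $\xi$, admissible for $K$, periodic in space and stationary in time, with the following properties.

(i) For $\epsilon>0$, $Z^\epsilon$ is a renormalised canonical lift of $C_\epsilon e^{\pm i\beta\Phi_\epsilon}$, and the counterterms in the equation cancel. That is, let $V$ be a function-like modelled distribution of order $\gamma>\alpha$ on an open set, with $V-\mathcal I F(V)$ polynomial below order $\gamma$. Then the reconstruction operator $\mathcal R$ of $Z^\epsilon$ satisfies
$$
 \mathcal RF(V)=\lambda C_\epsilon\sin\big(\beta(\Phi_\epsilon+\mathcal RV)\big).
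$$

(ii) $\tn{Z^0}_I$ has moments of all orders, and $\tn{Z^\epsilon;Z^0}_I\to0$ in probability.
\end{theorem}

(The cancellation in (i) takes place between a tree and its charge conjugate, so the value of $\lambda$ plays no role.)

Put $f_\epsilon=\xi_\epsilon-L\Phi_\epsilon$. This is $-m^2\Phi_\epsilon$ plus the convolution of $\xi_\epsilon$ with a smooth compactly supported kernel. By the usual Gaussian estimates, $\Phi_\epsilon\to\Phi$ and $f_\epsilon\to f$ in $C(I,\Cc)$, with all moments. We measure the enhanced noise by
\begin{align*}
 N^\epsilon_I&=1+\tn{Z^\epsilon}_I+\|\Phi_\epsilon\|_I+\|f_\epsilon\|_I,\\
 d_I(\epsilon,\epsilon')&=\tn{Z^\epsilon;Z^{\epsilon'}}_I+\|\Phi_\epsilon-\Phi_{\epsilon'}\|_I+\|f_\epsilon-f_{\epsilon'}\|_I .
\end{align*}
Fix a sequence $\epsilon_i\downarrow0$ such that the event
$$
 \Omega_0=\{d_I(\epsilon_i,0)\to0\ \mbox{for every compact } I\}
$$
has probability one. The remainder splits as $v_\epsilon=w_\epsilon+W_\epsilon$, where
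\begin{equation}\label{defw}
 w_\epsilon(t)=X_\epsilon(t)-\Phi_\epsilon(t)=P_{t-s}v_\epsilon(s)+\int_s^tP_{t-\tau}(f_\epsilon+h)(\tau)\,d\tau .
\end{equation}

We need local well-posedness in a form that admits controls of size $1/\delta$ on intervals of length $\delta$. The proof is deferred to the appendix.

\begin{lemma}\label{local}
There are deterministic $\theta\in(0,1-\kappa/2)$, $q<\infty$ and $C_0\ge1$ with the following property. Let $\epsilon>0$, $I=[s,s+\delta]$, $A\ge1$, $N\ge N_I^\epsilon$, and assume
\begin{equation}\label{small}
 \|v_\epsilon(s)\|+\delta\|h\|_I\le A,\qquad C_0A^2N\delta^\theta\le1 .
\end{equation}
Then
\begin{equation}\label{Wbound}
 \sup_{t\in I}|W_\epsilon(t)|_\infty\le C_0A^2N\delta^\theta .
\end{equation}
If $(\epsilon',u_0',h')$ satisfies the same assumptions and $u'_{\epsilon'}$ is its solution, then
\begin{equation}\label{loclip}
 \|u_\epsilon-u'_{\epsilon'}\|_I\le C(A,N)\big(\|u_0-u_0'\|+\|h-h'\|_{q,I}+d_I(\epsilon,\epsilon')\big).
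\end{equation}
\end{lemma}

Recall that $|P_tg|_\infty\le Ct^{-\kappa/2}\|g\|$ for $t\le1$. Enlarging $C_0$, we therefore also have, for $\delta\le 1$,
\begin{equation}\label{duh}
 \Big|\int_s^tP_{t-\tau}g(\tau)\,d\tau\Big|_\infty\le C_0\delta^\theta\|g\|_I,\qquad t\in I .
\end{equation}

\section{Global Lipschitz regularity of the solution map}\label{sec3}

\begin{theorem}\label{thmapriori}
For each $\eta>0$ there is a deterministic $C_\eta$ such that, for $\epsilon>0$, $t\in I=[s,s+1]$ and $v_\epsilon(s)\in L^\infty$,
\begin{equation}\label{apriori}
 |v_\epsilon(t)|_\infty\le\big(e^{-m^2(t-s)}+\eta\big)|v_\epsilon(s)|_\infty+C_\eta\big(N_I^\epsilon+\|h\|_I\big)^{1/\theta}.
\end{equation}
There are also deterministic $C,r$ such that, for every $u_0\in\Cc$ and with $I'=[s,s+2]$,
\begin{equation}\label{rough}
 \|v_\epsilon\|_I+|v_\epsilon(s+1)|_\infty\le C\big(\|u_0\|+N^\epsilon_{I'}+\|h\|_{I'}\big)^r .
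\end{equation}
\end{theorem}

\begin{corollary}\label{corlip}
Let $I=[s,T]$, $I'=[s,T+2]$ and $\epsilon,\epsilon'>0$. Suppose that $\|u_0\|$, $\|u_0'\|$, $\|h\|_{I'}$, $\|h'\|_{I'}$, $N_{I'}^\epsilon$ and $N_{I'}^{\epsilon'}$ are at most $B$. Then
\begin{equation}\label{globlip}
 \|u_\epsilon-u'_{\epsilon'}\|_I\le C(B,T-s)\big(\|u_0-u_0'\|+\|h-h'\|_{q,I}+d_I(\epsilon,\epsilon')\big).
\end{equation}
\end{corollary}

The proofs use two properties of (\ref{reg}) in which the diverging constant $C_\epsilon$ does not appear.

\begin{lemma}\label{comp}
Let $\epsilon>0$. If $u_0'-u_0$ and $h'-h$ are bounded non-negative functions, then $u_\epsilon^h(t;s,u_0)\le u_\epsilon^{h'}(t;s,u_0')$ for $t\ge s$. Moreover,
\begin{equation}\label{period}
 u_\epsilon^h(t;s,u_0+c)=c+u_\epsilon^{h-m^2c}(t;s,u_0),\qquad c\in\ell\Z .
\end{equation}
\end{lemma}

{\bf Proof: } Let $D$ be the first solution minus the second. It is bounded on bounded time intervals. It is a mild solution of $LD=zD+h-h'$ for a function $z$ with $|z|\le Q:=|\lambda|\beta C_\epsilon$. Add $QD$ to both sides and use Duhamel's formula for $L+Q$. Since $0\le z+Q\le2Q$, the positive part of $D$ satisfies
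$$
 |D_+(t)|_\infty\le2Q\int_s^t|D_+(\tau)|_\infty\,d\tau ,
$$
and so vanishes. The two sides of (\ref{period}) solve the same equation, because $Lc=m^2c$ and $\beta c\in2\pi\Z$. QED

\medskip
{\bf Proof of Theorem \ref{thmapriori}.}

Write $N=N_I^\epsilon+\|h\|_I$ and $M=|v_\epsilon(s)|_\infty$. For an integer $J\ge1$ set
$$
 \delta=1/J,\qquad t_j=s+j\delta,\qquad A=1+m^2(M/J+\ell+2).
$$
Since $A^2\le C(1+M^2/J^2)$, the inequality $C_0A^2N\delta^\theta\le1$ holds for
\begin{equation}\label{defJ}
 J=\Big\lceil(C_1N)^{1/\theta}+(C_1NM^2)^{1/(2+\theta)}\Big\rceil
\end{equation}
with $C_1$ large. In particular $\delta N\le1$. We claim that, for $0\le j<J$,
\begin{equation}\label{step}
 |v_\epsilon(t)|_\infty\le e^{-m^2(t-t_j)}|v_\epsilon(t_j)|_\infty+\ell+2,\qquad t\in[t_j,t_{j+1}].
\end{equation}
Assume this for the earlier steps, so that $|v_\epsilon(t_j)|_\infty\le M+(\ell+2)j$. Choose $c\in\ell\Z$ with
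$$
 |v_\epsilon(t_j)|_\infty\le c\le|v_\epsilon(t_j)|_\infty+\ell .
$$
Let $\tilde v$ be the remainder of the solution which starts from $\Phi_\epsilon(t_j)$ at time $t_j$ and has control $h-m^2c$. Lemma \ref{comp} gives $v_\epsilon\le c+\tilde v$.

Now $\tilde v(t_j)=0$, and $\delta\|h-m^2c\|_I\le A$ because $c\le M+(\ell+2)J$. So Lemma \ref{local} applies to this solution on $[t_j,t_{j+1}]$. By (\ref{defw}),
$$
 c+\tilde v(t)=c\,e^{-m^2(t-t_j)}+\int_{t_j}^tP_{t-\tau}(f_\epsilon+h)(\tau)\,d\tau+\tilde W(t).
$$
The last two terms are each at most $1$ in absolute value, by (\ref{duh}) and (\ref{Wbound}). This is the upper bound for $v_\epsilon$ required in (\ref{step}). The lower bound follows with $-c$ in place of $c$.

Iterating (\ref{step}) gives $|v_\epsilon(t)|_\infty\le e^{-m^2(t-s)}M+(\ell+2)J$. By (\ref{defJ}) and Young's inequality,
$$
 (\ell+2)J\le CN^{1/\theta}+C\,(N^{1/\theta})^{\frac{\theta}{2+\theta}}M^{\frac2{2+\theta}}\le\eta M+C_\eta N^{1/\theta}.
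$$
This proves (\ref{apriori}).

For (\ref{rough}), use Lemma \ref{local} with $N=N_{I'}^\epsilon+\|h\|_{I'}$, $A=\|u_0\|+N$ and $\delta=(C_0A^2N)^{-1/\theta}$. Together with (\ref{defw}) it gives $\|v_\epsilon\|_{[s,s+\delta]}\le CA$ and $|v_\epsilon(s+\delta)|_\infty\le CA\delta^{-\kappa/2}$. Then apply (\ref{apriori}) from time $s+\delta$. QED

\medskip
{\bf Proof of Corollary \ref{corlip}.}

By (\ref{rough}) and repeated use of (\ref{apriori}), both remainders are bounded in $\Cc$ on $I$ by a constant $A_0=A_0(B,T-s)$. Take $A=A_0+B$ and $N=B$, and cut $I$ into equal pieces whose length satisfies (\ref{small}). Their number depends only on $B$ and $T-s$. Apply (\ref{loclip}) on each piece in turn. QED

\begin{corollary}\label{corglobal}
On $\Omega_0$ the limit $u^h(\cdot\,;s,u_0)=\lim_iu_{\epsilon_i}^h(\cdot\,;s,u_0)$ exists in $C([s,T],\Cc)$, simultaneously for all $s<T$, $u_0\in\Cc$ and controls $h$. For fixed data, $u_\epsilon\to u$ in probability as $\epsilon\to0$. In particular the renormalised equation (\ref{SG}) does not explode. Moreover:

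(a) On $\Omega_0$, $u$ has the flow property. Theorem \ref{thmapriori}, Corollary \ref{corlip} and Lemma \ref{comp} hold for $\epsilon=\epsilon'=0$. So does the implication from (\ref{small}) to (\ref{Wbound}), after enlarging $C_0$.

(b) Let $h$ be a deterministic control which is a bounded function of compact support. Then almost surely, for all $s$ and $u_0$,
\begin{equation}\label{shift}
 u(\cdot\,;s,u_0)(\xi+h)=u^h(\cdot\,;s,u_0)(\xi).
\end{equation}

(c) For deterministic $h$, the map $u^h(t;s,\cdot)$ is measurable with respect to the noise on $[s,t]$. For $h=0$ the solutions form a time-homogeneous Feller Markov process on $\Cc$.
\end{corollary}

{\bf Proof: } Both convergence statements follow from (\ref{globlip}). That estimate also allows the data to vary with $i$: it suffices that the initial data converge in $\Cc$, and that the controls stay bounded and converge in $L^q$.

Order relations and $L^\infty$ bounds are preserved under limits in $\Cc$, which gives (a). For (\ref{apriori}) and (\ref{Wbound}) we start the approximations from $\Phi_{\epsilon_i}(s)+v(s)$, and use $N_I^{\epsilon_i}\le2N_I$ for large $i$.

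For (b), note that $u_\epsilon(\xi+h)=u_\epsilon^{\rho_\epsilon*h}(\xi)$. By the Cameron--Martin theorem, $\xi$ and $\xi+h$ both lie in $\Omega_0$ almost surely. Now let $\epsilon=\epsilon_i\to0$.

Finally, $u_\epsilon^h(t;s,\cdot)$ only uses the noise on $[s-\epsilon^2,t+\epsilon^2]$. The completed $\sigma$-fields of white noise on these intervals decrease to that of $[s,t]$. Together with the flow property, stationarity and continuity in $u_0$, this gives (c). QED

\section{Delayed cancellation of the nonlinearity}\label{sec4}

In this section a sample in $\Omega_0$ is fixed, and all solutions start from $u_0\in\Cc$ at time $0$. Let $h$ be a control, and let $X^h$ solve $LX^h=\xi+h$ with $X^h(0)=u_0$.

Given $T>0$ and $n\ge1$, put $\delta=T/n$ and $t_j=j\delta$. Define a control $k_n$, vanishing outside $[0,T)$, by
\begin{equation}\label{defk}
 k_n(t)=-\frac1\delta P_{t-t_j}D_j\quad\mbox{on }[t_j,t_{j+1}),\qquad
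 D_j=u^{h+k_n}(t_j)-X^h(t_j).
\end{equation}
This is a recursion, since $D_j$ depends only on $k_n$ before time $t_j$. Note that $D_0=0$.

\begin{theorem}\label{thmdelay}
There is $C<\infty$, depending on the sample and on $u_0,h,T$, such that for all large $n$
$$
 \sup_{t\le T}|u^{h+k_n}(t)-X^h(t)|_\infty\le Cn^{-\theta},\qquad
 \sup_{t\le T}|k_n(t)|_\infty\le Cn^{1-\theta}.
$$
\end{theorem}

Let $\mathcal P(u_0)=\{g\in C([0,T],\Cc):g(0)=u_0\}$. Fix a deterministic countable set $\mathcal H\subset C_c^\infty(\R\times\T^2)$ whose restrictions to $[0,T]$ are dense in $C([0,T],\Cc)$.

\begin{corollary}\label{cordense}
The set $\{u^h:h\in\mathcal H\}$ is dense in $\mathcal P(u_0)$.
\end{corollary}

\begin{corollary}\label{corpush}
For constant controls $b\in\R$, the essential infimum of $u^b(1)-\Phi(1)$ over $\T^2$ tends to $+\infty$ as $b\to+\infty$.
\end{corollary}

{\bf Proof of Theorem \ref{thmdelay}.}

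With $I=[0,T]$, set
$$
 A=2+\|X^h-\Phi\|_I+\|h\|_I,\qquad e_n=C_0A^2N_I\delta^\theta .
$$
The constant $A$ does not depend on $n$. Take $n$ so large that $e_n\le1$. We show by induction that $|D_j|_\infty\le e_n$.

Assume this for some $j<n$, and restart the equation at time $t_j$ from $X^h(t_j)+D_j$. The remainder at that time has norm at most $\|X^h-\Phi\|_I+1$. On the next step the control satisfies $\delta\|h(t)+k_n(t)\|\le\|h\|_I+1$. Hence (\ref{small}) holds on $[t_j,t_{j+1}]$. The linear part of the restarted solution is
$$
 X^h(t)+P_{t-t_j}D_j-\frac1\delta\int_{t_j}^tP_{t-\tau}P_{\tau-t_j}D_j\,d\tau .
$$
By the semigroup property and (\ref{Wbound}), it follows that on $[t_j,t_{j+1}]$
\begin{equation}\label{key}
 u^{h+k_n}(t)-X^h(t)=\Big(1-\frac{t-t_j}\delta\Big)P_{t-t_j}D_j+W_j(t),\qquad |W_j(t)|_\infty\le e_n .
\end{equation}
At $t=t_{j+1}$ the first term vanishes. Thus $D_{j+1}=W_j(t_{j+1})$, and the induction is complete. Now (\ref{key}) bounds the first supremum by $2e_n$, and (\ref{defk}) bounds the second by $e_n/\delta$. QED

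\medskip
{\bf Proof of Corollary \ref{cordense}.}

Let $g\in\mathcal P(u_0)$ and $\eta>0$. The path $g-X^0$ is continuous in $\Cc$ and starts at $0$. So there is a smooth $\psi$ with $\psi(0)=0$ and $\|g-X^0-\psi\|_{[0,T]}<\eta$. For $h=L\psi$ we have $X^h=X^0+\psi$. By Theorem \ref{thmdelay}, $\|u^{h+k_n}-g\|_{[0,T]}<2\eta$ for some $n$.

The control $h+k_n$ is piecewise continuous. It is therefore the limit in $L^q([0,T],\Cc)$ of a sequence in $\mathcal H$ which is bounded in $\|\cdot\|_{[0,T]}$. Values of a control outside $[0,T]$ do not affect the solution on $[0,T]$. So (\ref{globlip}) provides $h'\in\mathcal H$ with $\|u^{h'}-g\|_{[0,T]}<3\eta$. QED

\medskip
{\bf Proof of Corollary \ref{corpush}.}

Fix a constant $b'$. Theorem \ref{thmdelay} with $T=1$ gives a control $k$ which is a bounded function and satisfies $u^{b'+k}(1)\ge X^{b'}(1)-1$. For every $b\ge b'+\sup|k|$, comparison yields
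$$
 u^b(1)-\Phi(1)\ge X^0(1)-\Phi(1)-1+b'\int_0^1e^{-m^2\tau}d\tau .
$$
The function $X^0(1)-\Phi(1)$ is bounded by (\ref{defw}), and $b'$ is arbitrary. QED

\medskip
{\bf Remark:} The controls $k_n$ need not stay bounded, and we make no claim about the enhancement of $\xi+h+k_n$. Only the model of the original sample was used. This is why the number of trees, which diverges as $\beta^2\uparrow8\pi$, causes no difficulty.

\section{Application to the Support Theorem}\label{sec5}

\begin{theorem}\label{thmsupport}
Let $\beta^2<8\pi$, $\lambda\in\R$, $m\ge0$, $T>0$ and $u_0\in\Cc$. The support of the law of $u(\cdot\,;0,u_0)$ in $C([0,T],\Cc)$ is $\mathcal P(u_0)$.
\end{theorem}

{\bf Proof: } The set $\mathcal P(u_0)$ is closed and carries the law. Let $O$ be a non-empty relatively open subset of it. By Corollary \ref{cordense},
$$
 \Omega_0\subset\bigcup_{h\in\mathcal H}\{u^h\in O\}.
$$
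The union is countable, so $\PP(u^h\in O)>0$ for some {\it deterministic} $h\in\mathcal H$. By (\ref{shift}) this says that $\PP(u(\xi+h)\in O)>0$. The laws of $\xi+h$ and $\xi$ are equivalent, hence $\PP(u\in O)>0$. QED

\medskip
Evaluation at time $T$ maps $\mathcal P(u_0)$ continuously onto $\Cc$, and we obtain irreducibility.

\begin{corollary}\label{corirr}
For every $u_0\in\Cc$ and $T>0$, the law of $u(T;0,u_0)$ charges every non-empty open subset of $\Cc$.
\end{corollary}

\section{Application to ergodicity}\label{sec6}

In this section $m>0$. As before, $\beta^2<8\pi$ and $\lambda\in\R$ are arbitrary.

\begin{theorem}\label{thmsync}
There are $c,C>0$ such that, for all $u_0,u_0'\in\Cc$ and $t\ge0$,
$$
 \E\|u(t;0,u_0)-u(t;0,u_0')\|\le C\big(1+\|u_0\|+\|u_0'\|\big)^{2r}e^{-ct}.
$$
\end{theorem}

\begin{corollary}\label{corerg}
The dynamical sine-Gordon model has exactly one invariant probability measure $\mu$ on $\Cc$. It has full support and moments of all orders. In the Wasserstein distance $\mathcal W_1$ of $\Cc$,
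$$
 \mathcal W_1\big(\mathrm{Law}\,u(t;0,u_0),\mu\big)\le C(1+\|u_0\|)^{2r}e^{-ct}.
$$
\end{corollary}

We first put the a priori bound in a form which is local in the noise. Let $a=(1+e^{-m^2})/2<1$, and for $j\in\Z$ set
$$
 Y_j=\sup_{y\in\mathbb Q}\Big(\big|u(j+1;j,\Phi(j)+y)-\Phi(j+1)\big|_\infty-a|y|\Big).
$$
By (\ref{apriori}), $0\le Y_j\le CN_{[j,j+1]}^{1/\theta}$, so $Y_j$ has all moments. The sequence is stationary. Since $\Phi(j)$ depends only on the noise on $[j-1,j]$, the variable $Y_j$ depends only on the noise on $[j-1,j+1]$. By comparison, every uncontrolled solution with $v(j)\in L^\infty$ satisfies
\begin{equation}\label{lyap}
 |v(j+1)|_\infty\le a|v(j)|_\infty+Y_j .
\end{equation}
Together with Theorem \ref{thmapriori} this gives, for all $1\le p<\infty$,
\begin{equation}\label{moments}
 \sup_{t\ge0}\ \E\|u(t;0,u_0)\|^p\le C_p(1+\|u_0\|)^{rp}.
\end{equation}

The main step concerns two solutions which enclose all moderate initial data.

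\begin{lemma}\label{gap}
For $t\ge0$ let $n=\lfloor t\rfloor$ and $u^\pm=u(\cdot\,;0,\Phi(0)\pm a^{-n/2})$. Then $u^-\le u^+$, and for each $p\in[1,\infty)$ there are $c,C>0$, independent of $t$, with
$$
 \E|u^+(t)-u^-(t)|_p\le Ce^{-ct}.
$$
\end{lemma}

{\bf Proof: } The order follows from comparison. By (\ref{lyap}), the remainders satisfy
\begin{equation}\label{vpm}
 |v^\pm(j)|_\infty\le1+\sum_{i=0}^{j-1}a^{j-1-i}Y_i,\qquad j\ge n/2 .
\end{equation}
By (\ref{apriori}), each moment of $|v^\pm(t)|_\infty$ is therefore bounded uniformly in $t$. In view of $|g|_p\le|g|_1^{1/p}|g|_\infty^{1-1/p}$ and H\"older's inequality, it suffices to treat $p=1$ and $n\ge20$.

We shall construct a copy of $u^-$ which, with high probability, ends up {\it above} $u^+$. One attempt is made on each block $[j,j+1]$ with $j$ in
$$
 \mathcal J=\{j\in2\Z:\ n/2\le j<n\},\qquad n/4-1\le\#\mathcal J\le n/4+1 .
$$

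{\it Step 1: the remainders are usually bounded.} For $R'\ge1$ let $B_i$ be the number of integers $l\ge0$ with $a^{l/2}Y_i>R'$. Then $B_i\le C(1+\log_+Y_i)$, and $B_i\to0$ as $R'\to\infty$. By dominated convergence we can fix $R'$ with $\E e^{2B_0}\le e^{1/40}$. The $B_i$ with even index are independent, and so are those with odd index. The inequalities of Markov and Cauchy--Schwarz give
$$
 \PP\Big(\sum_{i=0}^{n-1}B_i>\frac n{40}\Big)\le e^{-n/40}\big(\E e^{2B_0}\big)^{n/2}\le e^{-n/80}.
$$
Put $R=1+R'/(1-\sqrt a)$. If $j\in\mathcal J$ and $|v^\pm(j)|_\infty>R$, then (\ref{vpm}) forces $a^{(j-1-i)/2}Y_i>R'$ for some $0\le i<j$. Each $i$ accounts for at most $B_i$ such $j$. Hence, for either sign,
\begin{equation}\label{count}
 \PP\big(\#\{j\in\mathcal J:|v^\pm(j)|_\infty>R\}>n/40\big)\le e^{-n/80}.
\end{equation}

{\it Step 2: a shift which reverses the order.} Let $G_j$ be the integral of $\xi$ over $[j,j+1]\times\T^2$, a standard normal variable. For $b>0$ let $E_j$ be the event that $G_j\le2$ and
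$$
 u^b(j+1;j,\Phi(j)-R)\ \ge\ u(j+1;j,\Phi(j)+R).
$$
By Corollary \ref{corpush} and stationarity we can fix a deterministic $b$ with $\PP(E_j)\ge9/10$. The event $E_j$ depends only on the noise on $[j-1,j+1]$, so the $E_j$, $j\in\mathcal J$, are independent. By Hoeffding's inequality, with probability at least $1-Ce^{-cn}$ at most $n/20$ of them fail.

{\it Step 3: shifting without changing the law.} Let $U_j$ be independent uniform variables on $[0,1]$, independent of $\xi$. Set
$$
 \mathsf p(x)=\tfrac12\min\big(1,e^{-bx-b^2/2}\big),\qquad
 \sigma_j=\mathbf 1_{\{U_j\le\mathsf p(G_j)\}}-\mathbf 1_{\{U_j>1-\mathsf p(-G_j)\}} .
$$
This is a Metropolis step. If $\varphi$ is the standard normal density, then $\varphi(x)\mathsf p(x)=\varphi(x+b)\mathsf p(-x-b)$, so $G_j+b\sigma_j$ is again standard normal. Let $h_j=b\mathbf 1_{[j,j+1)}$. Adding $\sigma_jh_j$ to the noise on $[j,j+1]$ replaces $G_j$ by $G_j+b\sigma_j$. It leaves the orthogonal component unchanged, and that component is independent of $(G_j,U_j)$. The result is therefore again a white noise on $[j,j+1]$. Consequently
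$$
 \xi'=\xi+\sum_{j\in\mathcal J}\sigma_jh_j
$$
is a white noise. At even times $j$ the field $\Phi(j)$ is the same for $\xi$ and $\xi'$, because nothing is added on $(j-1,j)$.

Let $u'=u^-(\xi')$. The shift takes finitely many values. So, by (\ref{shift}), $u'$ is almost surely the solution driven by $\xi$ with control $\sum_j\sigma_jh_j$.

Call $j\in\mathcal J$ {\it good} if $E_j$ holds and
$$
 |u^+(j)-\Phi(j)|_\infty\le R,\qquad |u'(j)-\Phi(j)|_\infty\le R .
$$
Apply (\ref{count}) to $\xi$ and to $\xi'$, and use Step 2. With probability at least $1-Ce^{-cn}$, the number of good indices is at least $n/4-1-n/10\ge n/10$.

Call $j$ a {\it success} if it is good and $\sigma_j=1$. Whether $j$ is good is determined by $\xi$ and $(U_i)_{i<j}$. Given these variables, a good $j$ is a success with probability $\mathsf p(G_j)\ge\mathsf p(2)>0$. Conditioning successively at the good indices, we find
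\begin{equation}\label{fail}
 \PP(\mbox{no success})\le Ce^{-cn}+(1-\mathsf p(2))^{n/10}.
\end{equation}

{\it Step 4: stopping at the first success.} Let $j_*$ be the first success, with $j_*=\infty$ if there is none, and put
$$
 \xi''=\xi+\sum_{j\in\mathcal J,\ j\le j_*}\sigma_jh_j,\qquad u''=u^-(\xi'').
$$
By Corollary \ref{corglobal}(c), the event $\{j\le j_*\}$ is determined by the noise before time $j$ and by $(U_i)_{i<j}$. Conditionally on this past, $\xi''$ on $[j,j+1]$ is either $\xi$ or its Metropolis modification, and in both cases a white noise. Thus $\xi''$ is a white noise, and $u''(t)$ has the law of $u^-(t)$.

By (\ref{shift}) again, $u''$ is the solution driven by $\xi$ with the stopped control. If $j_*=j$, then $u''(j)=u'(j)$, and comparison together with $E_j$ gives
$$
 u''(j+1)\ge u^b(j+1;j,\Phi(j)-R)\ge u(j+1;j,\Phi(j)+R)\ge u^+(j+1).
$$
From time $j+1\le t$ on, both follow the uncontrolled flow of $\xi$. Hence $u''(t)\ge u^+(t)$ whenever $j_*<\infty$.

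Write $\langle g\rangle$ for the integral of $g$ over $\T^2$. Then
\begin{align*}
 \E|u^+(t)-u^-(t)|_1&=\E\langle u^+(t)\rangle-\E\langle u''(t)\rangle\\
 &\le\E\Big[\big(|\langle u^+(t)\rangle|+|\langle u''(t)\rangle|\big)\mathbf 1_{\{j_*=\infty\}}\Big].
\end{align*}
The second moments of $\langle u^\pm(t)\rangle$ are bounded uniformly in $t$. Cauchy--Schwarz and (\ref{fail}) complete the proof. QED

\medskip
{\bf Proof of Theorem \ref{thmsync}.}

By (\ref{moments}) we may take $t\ge1$. Let $n=\lfloor t-1\rfloor$ and $S=1+\|u_0\|+\|u_0'\|$. Let $H$ be the larger of the $L^\infty$ norms of the two remainders at time $1$. By (\ref{rough}), $\E H^2\le CS^{2r}$.

On $\{H\le a^{-n/2}\}$ both solutions lie between $u(\cdot\,;1,\Phi(1)\pm a^{-n/2})$. For $p>2/\kappa$ the space $L^p$ embeds in $\Cc$. So, by Lemma \ref{gap} and stationarity, this event contributes at most $Ce^{-ct}$ to the expectation. Its complement has probability at most $Ca^nS^{2r}$. By Cauchy--Schwarz and (\ref{moments}), it contributes at most $Ca^{n/2}S^{2r}$. QED

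\medskip
{\bf Proof of Corollary \ref{corerg}.}

Let $\mu_t$ be the law of $u(t;0,0)$. The Markov property, Theorem \ref{thmsync} and (\ref{moments}) give $\mathcal W_1(\mu_{t+s},\mu_t)\le Ce^{-ct}$ for all $s\ge0$. Hence $\mu_t$ converges to a probability measure $\mu$. It is invariant by the Feller property, and has all moments by (\ref{moments}). Integrating Theorem \ref{thmsync} against $\mu(du_0')$ gives the stated rate.

If $\nu$ is any invariant probability measure and $\phi$ is bounded and Lipschitz, then
$$
 \nu(\phi)=\int\E\phi(u(t;0,u_0))\,\nu(du_0)\to\mu(\phi)
$$
by dominated convergence. So $\nu=\mu$. Full support follows from invariance and Corollary \ref{corirr}. QED

\appendix

\section{Proof of Lemma \ref{local}}

Choose exponents with
$$
 \max(\alpha,1)<\gamma<2-\kappa,\qquad \gamma+\kappa+2/q<2,\qquad 0<2\theta<2-\alpha-3\kappa ,
$$
avoiding the integer values excluded in the Schauder estimates. Note that (\ref{small}) implies $\delta\le1$ and $\delta N\le1$.

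Let $\Dc^{\gamma,\eta}$ denote the spaces of modelled distributions on $(s,s+\delta]\times\T^2$ with a singularity at $\{t=s\}$, as in \cite[Definition 6.2]{H}. We use two facts from \cite{H}.

\smallskip
(P) (Proposition 6.12.) Let $V_i\in\Dc^{\gamma_i,\eta_i}$ take values in sectors of regularity $\alpha_i$, $i=1,2$. Their product is bounded bilinearly in the space with exponents
$$
 (\gamma_1+\alpha_2)\wedge(\gamma_2+\alpha_1)\quad\mbox{and}\quad(\eta_1+\alpha_2)\wedge(\eta_2+\alpha_1)\wedge(\eta_1+\eta_2).
$$

(S) (Proposition 6.9, Theorem 7.1, Lemma 7.3.) Let $U\in\Dc^{\gamma-\alpha,\eta}$ take values in a sector of regularity $-\alpha$, with $2\theta-2<\eta\le-\alpha$. Its reconstruction on $\{t>s\}$ has a unique extension of parabolic regularity $\eta$ which vanishes for $t<s$. There is a linear map $\mathcal G$ such that $\mathcal GU$ is function-like, $\mathcal GU-\mathcal IU$ is polynomial, $\mathcal R\mathcal GU$ is the convolution of that extension with the heat kernel, and
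$$
 \tn{\mathcal GU}_{\gamma,0}\le C\delta^\theta\tn{U}_{\gamma-\alpha,\eta}.
$$

The constants are uniform over bounded sets of admissible models. Both estimates also hold for differences taken with respect to two models, with an additional term proportional to the distance between the models.

\medskip
{\it Step 1: the linear part.} Let $C^\gamma$ be the parabolic H\"older space on $[\frac14,1]\times\R^2$. For a function $g$ on $(s,s+\delta]\times\T^2$ put
$$
 g^\sigma(t,x)=g(s+\sigma^2t,\sigma x),\qquad [g]_\nu=\sup_{0<\sigma\le\sqrt\delta}\sigma^\nu\|g^\sigma\|_{C^\gamma}.
$$
For $\nu\ge0$, the first order Taylor lift of $g$ has norm at most $C[g]_\nu$ in $\Dc^{\gamma,-\nu}$.

Dilation by $\sigma\le1$ multiplies the $B^{-\kappa}_{\infty,\infty}$ norm by at most $C\sigma^{-\kappa}$. In the rescaled version of (\ref{defw}) the forcing carries a further factor $\sigma^2$. The heat semigroup at time $t\le1$ maps $B^{-\kappa}_{\infty,\infty}$ to $B^\gamma_{\infty,\infty}$ with norm at most $Ct^{-(\gamma+\kappa)/2}$, and this function belongs to $L^{q/(q-1)}(0,1)$. The classical Schauder estimate at unit scale therefore gives
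\begin{align*}
 [w_\epsilon]_\kappa&\le C\big(\|v_\epsilon(s)\|+\delta\|f_\epsilon+h\|_I\big)\le CA,\\
 [w_\epsilon-w'_{\epsilon'}]_\kappa&\le C\mathsf d,
\end{align*}
where $\mathsf d=\|u_0-u_0'\|+\|h-h'\|_{q,I}+d_I(\epsilon,\epsilon')$. Directly from (\ref{defw}) we also have $\|X_\epsilon-X'_{\epsilon'}\|_I\le C\mathsf d$.

As $\gamma<2$, Taylor's formula shows that, for real $g$ and $g'$,
\begin{align*}
 \|e^{ig}\|_{C^\gamma}&\le C(1+\|g\|_{C^\gamma})^2,\\
 \|e^{ig}-e^{ig'}\|_{C^\gamma}&\le C(1+\|g\|_{C^\gamma}+\|g'\|_{C^\gamma})^2\|g-g'\|_{C^\gamma}.
\end{align*}
Hence the Taylor lifts $\mathbf E_\pm$ of $e^{\pm i\beta w_\epsilon}$ satisfy
\begin{equation}\label{Ebound}
 \tn{\mathbf E_\pm}_{\gamma,-3\kappa}\le CA^2,\qquad \tn{\mathbf E_\pm-\mathbf E'_\pm}_{\gamma,-3\kappa}\le CA^2\mathsf d .
\end{equation}

{\it Step 2: normalising the model.} Let $\Lambda$ multiply each symbol containing $n$ noises by $N^{-n}$. It respects products and commutes with $\mathcal I$. If $Z^\epsilon=(\Pi,\Gamma)$, then $\tilde Z=(\Pi\Lambda,\Lambda^{-1}\Gamma\Lambda)$ is an admissible model.

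The size of $\tilde Z$ is bounded by a deterministic constant. Indeed, $\Gamma$ never increases the number of noises, and those of its coefficients which preserve that number are fixed polynomials in the space-time increment. All other coefficients of $\Gamma$, and $\Pi$ on all non-polynomial symbols, gain a factor of at most $1/N$.

The map $\Lambda$ sends modelled distributions for $\tilde Z$ to modelled distributions for $Z^\epsilon$ with the same reconstruction. It intertwines the two maps $\mathcal G$.

{\it Step 3: the fixed point.} For the model $\tilde Z$ and function-like $\bW\in\Dc^{\gamma,0}$, set
$$
 \mathcal M\bW=\mathcal G\Big(\frac{\lambda N}{2i}\big(\mathbf E_+e^{i\beta\bW}\Xi_+-\mathbf E_-e^{-i\beta\bW}\Xi_-\big)-m^2\bW\Big).
$$
By (P), the function-like elements of $\Dc^{\gamma,0}$ form a Banach algebra, up to a constant in the norm. So the power series $e^{\pm i\beta\bW}$ is bounded and Lipschitz on the unit ball.

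By (P) and (\ref{Ebound}), the argument of $\mathcal G$ lies in $\Dc^{\gamma-\alpha,-\alpha-3\kappa}$. On the unit ball, its norm and its Lipschitz constant are at most $CA^2N$. By (S), the norm and the Lipschitz constant of $\mathcal M$ on that ball are at most $C_2A^2N\delta^\theta$, with $C_2$ deterministic.

Take $C_0\ge2C_2$. Under (\ref{small}), $\mathcal M$ is a contraction of the unit ball, and its fixed point satisfies
$$
 |\mathcal R\bW|\le\tn{\bW}_{\gamma,0}\le C_0A^2N\delta^\theta .
$$
For two sets of data, the two-model versions of (P) and (S) together with (\ref{Ebound}) give, after enlarging $C_2$,
$$
 \tn{\bW;\bW'}_{\gamma,0}\le\tfrac12\tn{\bW;\bW'}_{\gamma,0}+C(A,N)\,\mathsf d .
$$
Thus $|\mathcal R\bW-\mathcal R'\bW'|\le2C(A,N)\,\mathsf d$.

{\it Step 4: identification.} Let $V$ be the sum of $\Lambda\bW$ and the Taylor lift of $w_\epsilon$. For the model $Z^\epsilon$ we have
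$$
 \Lambda\bW=\mathcal G\big(F(V)-m^2\Lambda\bW\big).
$$
Since $\gamma<2$, the mass term contributes only polynomials below order $\gamma$. Theorem \ref{thmCHS}(i) therefore applies on $\{t>s\}$, and gives
$$
 \mathcal RF(V)=\lambda C_\epsilon\sin\big(\beta(X_\epsilon+\mathcal R\bW)\big).
$$
This function is bounded, so its extension by zero is the extension in (S). It follows that $\mathcal R\bW$ is a bounded solution of (\ref{mild}). Bounded solutions are unique, also among complex-valued functions, so $\mathcal R\bW=W_\epsilon$. Now (\ref{Wbound}) and (\ref{loclip}) follow from Steps 1 and 3. QED

\end{document}
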